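\documentclass[11pt,letterpaper,oneside,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\ep}{\varepsilon}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\tr}{tr}
\newtheorem{prop}{Proposition}[section]
\newtheorem{thm}[prop]{Theorem}
\newtheorem{lem}[prop]{Lemma}
\newtheorem{cor}[prop]{Corollary}
\numberwithin{equation}{section}

\begin{document}
\title{Dense sphere packings from symplectic lattices}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{11H31, 52C17, 14K20}
\keywords{symplectic lattice, sphere packing, period lattice, dual lattice}

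\begin{abstract}
Let $L$ be the period lattice of a principally polarized complex abelian variety of dimension $g$, and let $n=2g$. We prove that, for every $g$, the variety can be chosen so that $L$ packs spheres with density at least $cn^22^{-n}$, where $c>0$ is absolute. This gains a factor of order $n^2$ over the bound of Buser and Sarnak, and matches Klartag's bound for unrestricted lattices. We also show that in every dimension some lattice and its dual both reach this density.
\end{abstract}
\maketitle

\section{Introduction}

This article gives a new lower bound for the packing density of symplectic lattices. Let $n=2g$ and let $J(u,v)=(-v,u)$ on $\R^g\times\R^g$. A lattice $L\subset\R^n$ is \emph{symplectic} if it has covolume $1$ and $\ip{Jx}{x'}\in\Z$ for all $x,x'\in L$. Its dual $L^*$ is then $JL$. For any lattice $L$, we write $\lambda_1(L)$ for the length of a shortest nonzero vector and $\Delta(L)$ for the density of the packing by balls of radius $\lambda_1(L)/2$ centered on $L$.

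\begin{thm}\label{main}
There is an absolute constant $c>0$ such that, for every even $n\ge2$, some symplectic lattice $L\subset\R^n$ satisfies
\[
\Delta(L)\ge c\,n^2\,2^{-n}.
\]
\end{thm}

\begin{thm}\label{dual}
There is an absolute constant $c>0$ such that, for every $n\ge1$, some lattice $L\subset\R^n$ satisfies
\[
\min\big(\Delta(L),\Delta(L^*)\big)\ge c\,n^2\,2^{-n}.
\]
\end{thm}

In 1994, Buser and Sarnak \cite{BS} obtained the symplectic analogue of the Minkowski--Hlawka theorem, with $2$ in place of $cn^2$. Muetzel \cite{Mue} improved the constant for even $g$. Autissier \cite{Aut} replaced it by $m$ when $g=\varphi(m)$, which is of order at most $n\log\log n$. These are the best earlier bounds that we know of. For a lattice together with its dual, a constant follows from the theorem of Conway and Thompson \cite[Chapter II]{MH}, and an unbounded factor from the joint Poisson law of Str\"ombergsson and S\"odergren \cite{SS}.

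Much more was known without a duality requirement. Rogers \cite{Rog} reached a factor $cn$, Ball \cite{Ball} improved the constant, and Venkatesh \cite{Ven} reached $cn\log\log n$ in infinitely many dimensions. Klartag \cite{Kla} then proved the bound $cn^22^{-n}$ in all dimensions by means of a randomly evolving ellipsoid. The question is whether self-dual lattices can keep up with these gains. Our theorems show that they can, up to and including Klartag's. They give no new bound for unrestricted lattices, and we have not computed $c$.

Symplectic lattices are exactly the period lattices of principally polarized abelian varieties $(A,\Theta)$, with the metric given by the polarization. The Buser--Sarnak invariant of $A$ is $m(A)=\lambda_1(L)^2$, and Lazarsfeld \cite{Laz} proved that the Seshadri constant of $\Theta$ is at least $\frac\pi4m(A)$. A ball of radius $\lambda$ in $\R^{2g}$ has volume $(\pi\lambda^2)^g/g!$, so Theorem \ref{main} has the following consequence.

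\begin{cor}
For every $g\ge1$ there is a principally polarized complex abelian variety $(A,\Theta)$ of dimension $g$ with
\[
m(A)\ge\frac1\pi\big(c\,g^2\,g!\big)^{1/g}=\frac{g+\frac52\log g+O(1)}{\pi e},
\]
and whose Seshadri constant is at least $\frac14(c\,g^2\,g!)^{1/g}$.
\end{cor}

The bound of \cite{BS} has $\frac12$ in place of $\frac52$. In the same way, Theorem \ref{dual} shows that the Berg\'e--Martinet constant $\sup_L\lambda_1(L)\lambda_1(L^*)$ of \cite{BM} is at least $(n+5\log n+O(1))/(2\pi e)$.

Let us describe the proof. We start from a suitable symplectic lattice $L$ and replace it by $e^{Z/2}L$, where $Z$ is a small symmetric matrix which anticommutes with $J$. The new lattice is still symplectic. The squared length of a vector with direction $\hat x$ is multiplied by
\begin{equation}\label{intro-exp}
\ip{e^Z\hat x}{\hat x}=1+\ip{Z\hat x}{\hat x}+\tfrac12|Z\hat x|^2+O(\|Z\|^3).
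\end{equation}
We want to profit from the positive quadratic term while preventing the linear term from making any vector too short. For this we use Klartag's process \cite{Kla}, which is related to the random walk of Lovett and Meka \cite{LM}: the matrix performs a Brownian motion, and each linear term is frozen when it reaches its lower limit. We also follow \cite{Kla} in counting the frozen vectors.

Freezing reduces the quadratic term by $\ip{D\hat x}{\hat x}$, up to normalization, for some positive semidefinite matrix $D$. In the unrestricted problem one only follows the volume of an ellipsoid, and so only the trace of this loss matters. Here we need to control it at every short lattice vector, and the process does not prevent $D$ from being large at some of them. We therefore take $Z=X+Y$, where $X$ comes from the process and $Y$ is a deterministic correction. The matrix $Y$ is a combination of matrices of rank at most two, one for each affected vector; similar combinations are used to fit ellipsoids to random points \cite{KD}. It does little harm to the other vectors because, in the lattice $L$ that we construct, any $2\log n$ or so short vectors are nearly orthogonal in mean square.

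\section{Known results from probability}

The proof uses It\^o's formula and the following standard facts. We write $\|\cdot\|$ for the operator norm and $\|\cdot\|_F$ for the Frobenius norm.

\subsection{Continuous martingales}

The Dambis--Dubins--Schwarz theorem and the reflection principle give the next statement.

\begin{lem}[{\cite[Chapters III and V]{RY}}]\label{mart}
Let $M$ be a continuous real local martingale with $M_0=0$ and quadratic variation $[M]$. Let $\lambda,v>0$, and let $G$ be a centered Gaussian variable of variance $v$. Then
\[
\PP\big(M_t\ge\lambda\text{ and }[M]_t\le v\text{ for some }t\big)\le\PP(|G|\ge\lambda)\le2e^{-\lambda^2/(2v)}.
\]
\end{lem}

\subsection{Quadratic forms and nets}

\begin{lem}[{Hanson--Wright inequality, \cite[Theorem 1.1]{RV}}]\label{HW}
Let $\eta$ be a real random vector whose coordinates are independent, centered, and of subgaussian norm at most $\sigma$. For every real square matrix $Q\ne0$ and every $\lambda>0$,
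\[
\PP\big(|\eta^TQ\eta-\EE\,\eta^TQ\eta|>\lambda\sigma^2\big)\le2\exp\Big(-c\min\Big(\frac{\lambda^2}{\|Q\|_F^2},\frac{\lambda}{\|Q\|}\Big)\Big),
\]
where $c>0$ is absolute.
\end{lem}

The unit sphere of $\R^N$ has a $\delta$-net with at most $(1+2/\delta)^N$ points. The norm of a vector is at most twice its largest inner product with a point of a $\frac12$-net. For a symmetric matrix $X$, the norm $\|X\|$ is at most twice the maximum of $|\ip{Xa}a|$ over a $\frac14$-net. See \cite[Chapter 4]{Ver}.

\section{Setting up the deformation}

\subsection{Notation}

We prove the two theorems together, as two cases of one argument.
\begin{itemize}
\item[(S)] For Theorem \ref{main}, $n$ is even, $J$ is as above, and $\kappa=\frac12$.
\item[(D)] For Theorem \ref{dual}, $n$ is arbitrary, and we put $J=0$ and $\kappa=1$.
\end{itemize}
The letters $C$ and $c$ denote positive absolute constants which may change from line to line. They do not depend on the parameter $\ep\in(0,1)$, which we take sufficiently small in terms of them. We then assume that $n$ is sufficiently large in terms of $\ep$. The remaining dimensions are covered by $\Z^n$, after decreasing the constant in the theorems. We put
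\[
g=\lfloor n/2\rfloor,\qquad k=\lceil\log n\rceil,\qquad\tau=\log(\ep n^2),\qquad\text{so that }\ 0<\tau\le2k.
\]
Let $r$ be the radius of the ball of volume $\frac1{10}$ in $\R^n$. By Stirling's formula,
\begin{equation}\label{stirling}
r^2\sim\frac n{2\pi e}\qquad\text{and}\qquad\Big(\frac{2\pi er^2}n\Big)^{n/2}\le C\sqrt n.
\end{equation}
For nonzero $x,x'\in\R^n$ we define
\[
\hat x=\frac x{|x|},\qquad y(x)=n\log\frac{|x|}r,\qquad\rho(x,x')=\ip{\hat x}{\hat x'}^2+\ip{J\hat x}{\hat x'}^2.
\]
We call $y(x)$ the \emph{height} of $x$. The ball of radius $|x|$ has volume $e^{y(x)}/10$.

To a lattice $L$ we attach a set $\cL$ of vectors, each with a \emph{type} $s_x=\pm1$. It contains one vector of type $1$ from each pair $\pm x$ in $L\setminus\{0\}$. In case (D) it also contains, as separate elements, one vector of type $-1$ from each such pair in $L^*\setminus\{0\}$. We say that $x\in\cL$ is \emph{short} if $y(x)\le n^{2/3}$, and we put
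\[
\cN=\{x\in\cL:\ y(x)\le100k\}.
\]

\subsection{The initial lattice}

Let $G_t$ be a centered Gaussian variable of variance $2t$, and define
\[
\phi(y)=\int_0^\tau e^{-t/2}\,\PP(|G_t|\ge y)\,dt\qquad(y\ge0).
\]

\begin{prop}\label{initial}
There is a lattice $L$ of covolume $1$, symplectic in case \textup{(S)}, with the following properties.
\begin{enumerate}
\item[(a)] Every $x\in\cL$ has $y(x)>0$.
\item[(b)] We have $\sum_{x\text{ short}}e^{-2y(x)}\le C$ and $\sum_{x\text{ short}}\phi(y(x))\le Ce^{\tau/2}$.
\item[(c)] If $j\le2k$ and $x_1,\dots,x_j$ are distinct short elements of $\cL$, then
\[
\sum_{i\ne l}\rho(x_i,x_l)\le\frac Cn\Big(jk+\sum_{i=1}^jy(x_i)\Big).
\]
\end{enumerate}
\end{prop}

We prove this in Section \ref{complement}, and until then $L$ is such a lattice. Property (b) gives $|\cN|\le Ce^{200k}$. Property (c) with $j=2$ gives
\begin{equation}\label{pair}
\rho(v,x)\le\frac Cn\max(k,y(x))\qquad(v\in\cN,\ x\text{ short},\ x\ne v).
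\end{equation}
Moreover, for all $S,S'\subset\cN$,
\begin{equation}\label{mixing}
\sum_{\substack{v\in S,\ x\in S'\\v\ne x}}\rho(v,x)\le\frac Cn\,(|S|+k)(|S'|+k).
\end{equation}
To see this, cut $S$ into at most $(|S|+k)/k$ blocks of size at most $k$, and do the same for $S'$. By (c), each pair of blocks contributes at most $Ck^2/n$.

\subsection{The space of deformations}

Let $\fp$ be the space of real symmetric $n\times n$ matrices $Z$ with $ZJ=-JZ$, with inner product $\tr(ZZ')$. Its dimension is $n(n+2)/4$ in case (S) and $n(n+1)/2$ in case (D). For $Z\in\fp$ put $L_Z=e^{Z/2}L$. This lattice has covolume $e^{(\tr Z)/2}$ and dual $e^{-Z/2}L^*$. In case (S) it is symplectic, since $e^{Z/2}Je^{Z/2}=J$.

The element $x\in\cL$ is moved to $e^{s_xZ/2}x$, whose height is
\begin{equation}\label{newheight}
y_Z(x)=y(x)+\frac n2\log\ip{e^{s_xZ}\hat x}{\hat x}.
\end{equation}
We normalize the linear and quadratic terms of \eqref{intro-exp} as
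\[
\ell_x(Z)=\frac n2\,s_x\ip{Z\hat x}{\hat x},\qquad q_x(Z)=\frac n4\,|Z\hat x|^2.
\]
Jensen's inequality and the inequality $e^u\ge1+u+u^2/2+u^3/6$ give respectively
\begin{align}
y_Z(x)&\ge y(x)+\ell_x(Z),\label{jensen}\\
\ip{e^{s_xZ}\hat x}{\hat x}&\ge1+\frac2n\big(\ell_x(Z)+q_x(Z)\big)-\|Z\|^3.\label{taylor}
\end{align}
The matrix
\[
\xi_x=\hat x\hat x^T-(J\hat x)(J\hat x)^T
\]
lies in $\fp$. In case (S) we have $\ip{J\hat x}{\hat x}=0$ and $\ip{ZJ\hat x}{J\hat x}=-\ip{Z\hat x}{\hat x}$. Hence in both cases
\begin{equation}\label{xi}
\ip{Z\hat x}{\hat x}=\kappa\tr(Z\xi_x)\quad(Z\in\fp),\qquad\|\xi_x\|_F^2=1/\kappa.
\end{equation}

For a subspace $F\subset\fp$, let $\Sigma(F)=\sum E^2$, where $E$ runs over an orthonormal basis of $F$. This matrix does not depend on the basis. It is positive semidefinite and has trace $\dim F$. The orthogonal matrices which commute with $J$ preserve $\fp$ under conjugation and act transitively on the unit sphere of $\R^n$. Thus $\Sigma(\fp)$ is the scalar matrix $\frac{\dim\fp}nI$, and
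\begin{equation}\label{casimir}
\frac{\kappa n}2I\le\Sigma(\fp)\le\kappa nI,\qquad0\le\Sigma(F)\le\Sigma(\fp).
\end{equation}

\subsection{The random deformation}

Let $B_t$ be a standard Brownian motion in $\fp$. We define a continuous martingale in $\fp$ by $X_0=0$ and
\[
dX_t=\frac{\sqrt{8/\kappa}}n\,P_t\,dB_t.
\]
Here $x\in\cN$ is called \emph{frozen} from the first time at which $y(x)+\ell_x(X_t)=0$, the space $F_t$ is spanned by the $\xi_x$ with $x$ frozen at time $t$, and $P_t$ is the orthogonal projection of $\fp$ onto $F_t^\perp$. The process is constructed from one freezing time to the next. The projection is constant in between, and there are at most $|\cN|$ such times.

By \eqref{xi}, $\ell_x(X_t)$ is constant once $x$ is frozen. Writing $X=X_\tau$, we therefore have
\begin{equation}\label{barrier}
y(x)+\ell_x(X)\ge0\qquad(x\in\cN).
\end{equation}
Since $P_t$ is a contraction, \eqref{xi} also bounds the quadratic variations. For $x\in\cL$ and unit vectors $a,b$,
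\begin{equation}\label{qv}
[\ell_x(X)]_t\le2t,\qquad[\ip{Xa}b]_t\le\frac{16t}{n^2},\qquad[\tr X]_t\le\frac{16t}n.
\end{equation}
The loss caused by freezing is measured by
\[
D=\frac2{\kappa n}\int_0^\tau\Sigma(F_t)\,dt,\qquad d(x)=\ip{D\hat x}{\hat x}.
\]
By \eqref{casimir}, we have $0\le d(x)\le2\tau\le4k$.

\subsection{The correction and the basic inequality}

For weights $w_v\ge0$, to be chosen in Lemma \ref{weights}, we put
\begin{equation}\label{defY}
Y=\frac2n\sum_{v\in\cN}s_vw_v\xi_v,\qquad Z=X+Y.
\end{equation}
We expand $q_x(X+Y)$ and drop the nonnegative term $q_x(Y)$. This gives
\begin{equation}\label{basic}
y(x)+\ell_x(Z)+q_x(Z)\ge\cE_1(x)+\cE_2(x)+\cE_3(x)+\cE_4(x),
\end{equation}
where
\[
\cE_1(x)=y(x)+\ell_x(X),\quad\cE_2(x)=q_x(X),\quad\cE_3(x)=\ell_x(Y),\quad\cE_4(x)=\frac n2\ip{X\hat x}{Y\hat x}.
\]

\section{Proof of the density bounds from the main estimates}

\subsection{The estimates for each term}

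The conclusions of Lemmas \ref{sizeX} and \ref{quadratic} below hold together with positive probability. We fix such an outcome and take the weights of Lemma \ref{weights}. Then, uniformly for $x\in\cN$:
\begin{itemize}
\item the constrained term satisfies $\cE_1(x)\ge0$, by \eqref{barrier};
\item the quadratic term satisfies $\cE_2(x)\ge\tau-d(x)-1$, by Lemma \ref{quadratic};
\item the correction restores the loss, as $\cE_3(x)\ge d(x)-3$ by Lemma \ref{sizeY};
\item the cross term satisfies $\cE_4(x)=o(1)$, again by Lemma \ref{sizeY}.
\end{itemize}
Lemmas \ref{sizeX} and \ref{sizeY} also give
\begin{equation}\label{sizeZ}
\|Z\|\le C\sqrt{k/n},\qquad|\tr Z|\le2,\qquad\ell_x(Z)\ge-\tfrac34y(x)\quad(x\text{ short},\ x\notin\cN).
\end{equation}

\subsection{A lower bound for all the heights}

We claim that $y_Z(x)\ge\tau-6$ for every $x\in\cL$. There are three ranges.
\begin{enumerate}
\item Let $x\in\cN$. The right side of \eqref{basic} is at least $\tau-4-o(1)$, and $n\|Z\|^3=o(1)$. By \eqref{newheight} and \eqref{taylor},
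\[
y_Z(x)\ge y(x)+\frac n2\log\Big(1+\frac2n\big(\tau-5-y(x)\big)\Big)=\tau-5+O(k^2/n)\ge\tau-6.
\]
\item Let $x\notin\cN$ be short. By \eqref{jensen} and \eqref{sizeZ}, $y_Z(x)\ge y(x)/4\ge25k\ge\tau$.
\item If $x$ is not short, the same two statements give $y_Z(x)\ge n^{2/3}-C\sqrt{kn}\ge\tau$.
\end{enumerate}
Hence the ball of radius $\lambda_1(L_Z)$ has volume at least $e^{\tau-6}/10$. In case (D) the same is true for $L_Z^*$. Both lattices have covolume at most $e$, by \eqref{sizeZ}. The corresponding densities are therefore at least
\[
\frac{e^{\tau-7}}{10}\,2^{-n}=\frac{\ep}{10e^7}\,n^2\,2^{-n}.
\]
Since $L_Z$ is symplectic in case (S), this proves Theorems \ref{main} and \ref{dual}. \qed

\section{Details of the main estimates}

\subsection{The size of the random deformation}

\begin{lem}\label{sizeX}
With probability $1-o(1)$, all of the following hold:
\begin{gather}
\sup_{t\le\tau}\|X_t\|\le C\sqrt{k/n},\qquad|\tr X|\le1,\label{opX}\\
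|\ip{X\hat x}{\hat v}|+|\ip{X\hat x}{J\hat v}|\le Ck/n\qquad(x,v\in\cN),\label{entries}\\
\ell_x(X)\ge-y(x)/2\qquad(x\text{ short},\ x\notin\cN).\label{farX}
\end{gather}
\end{lem}

\begin{proof}
Lemma \ref{mart} and \eqref{qv} give, for unit vectors $a,b$,
\[
\PP\Big(\sup_{t\le\tau}|\ip{X_ta}b|\ge\lambda\Big)\le4\exp\Big(-\frac{\lambda^2n^2}{64k}\Big).
\]
For the operator norm, take $\lambda=C\sqrt{k/n}$ and sum over $a=b$ in a $\frac14$-net of at most $9^n$ points. For \eqref{entries}, take $\lambda=Ck/n$ and sum over at most $2|\cN|^2\le Ce^{400k}$ pairs. The bound for the trace follows from $[\tr X]_\tau=o(1)$.

If $y(x)>100k$, then \eqref{farX} fails for $x$ with probability at most
\[
2\exp\Big(-\frac{y(x)^2}{16\tau}\Big)\le2e^{-3y(x)}\le2e^{-100k}e^{-2y(x)}.
\]
By Proposition \ref{initial}(b), the sum of these probabilities over short $x$ is $o(1)$.
\end{proof}

\subsection{The quadratic term $\cE_2$}

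\begin{lem}\label{quadratic}
With probability at least $\frac12-o(1)$, we have
\[
q_x(X)\ge\tau-d(x)-1\quad(x\in\cN)\qquad\text{and}\qquad\|D\|_F^2\le C\ep n.
\]
\end{lem}

\begin{proof}
By It\^o's formula and \eqref{casimir},
\[
q_x(X)=M_\tau+\frac2{\kappa n}\int_0^\tau\big\langle(\Sigma(\fp)-\Sigma(F_t))\hat x,\hat x\big\rangle\,dt\ge M_\tau+\tau-d(x),
\]
where $M_t=\frac n2\int_0^t\ip{X_u\hat x}{dX_u\,\hat x}$. We have $[M]_\tau\le4\int_0^\tau\|X_t\|^2dt$, which is at most $Ck^2/n$ when \eqref{opX} holds. By Lemma \ref{mart}, the probability that \eqref{opX} holds and $M_\tau\le-1$ is at most $2e^{-cn/k^2}$. Summing over $x\in\cN$ shows that the first assertion holds with probability $1-o(1)$.

Let $m_t$ be the number of frozen vectors at time $t$. By Lemma \ref{mart} and \eqref{qv},
\[
\EE\,m_t\le\sum_{x\in\cN}\PP(|G_t|\ge y(x)).
\]
Also $\|\Sigma(F_t)\|_F^2\le\|\Sigma(F_t)\|\tr\Sigma(F_t)\le nm_t$. The Cauchy--Schwarz inequality gives
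\[
\|D\|_F^2\le\frac{16}n\Big(\int_0^\tau\sqrt{m_t}\,dt\Big)^2\le\frac{32e^{\tau/2}}n\int_0^\tau e^{-t/2}m_t\,dt.
\]
Thus, by Proposition \ref{initial}(b),
\[
\EE\,\|D\|_F^2\le\frac{32e^{\tau/2}}n\sum_{x\in\cN}\phi(y(x))\le\frac{Ce^\tau}n=C\ep n.
\]
Markov's inequality gives the second assertion with probability at least $\frac12$.
\end{proof}

\subsection{Choice of the weights}

From now on we fix an outcome for which Lemmas \ref{sizeX} and \ref{quadratic} both apply. For a function $w$ on $\cN$ and for $x\in\cN$, put
\[
(Rw)_x=\sum_{v\in\cN,\ v\ne x}w_v\,\rho(v,x).
\]

\begin{lem}\label{weights}
There are weights $0\le w_v\le5k$ such that
\[
\sum_{v\in\cN}w_v\le C\ep n\qquad\text{and}\qquad w_x-(Rw)_x\ge d(x)-3\quad(x\in\cN).
\]
\end{lem}

\begin{proof}
For $\lambda\ge1$, let $S_\lambda=\{v\in\cN:d(v)>\lambda\}$ and $N=|S_\lambda|$. If $N\ge1$, then \eqref{mixing} and Lemma \ref{quadratic} give
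\[
\lambda N\le\tr\Big(D\sum_{v\in S_\lambda}\hat v\hat v^T\Big)\le\|D\|_F\Big(N+\frac{C(N+k)^2}n\Big)^{1/2}\le C\sqrt\ep\,\big(\sqrt{nN}+N\big).
\]
For small $\ep$ we have $C\sqrt\ep\,N\le\lambda N/2$. It follows that
\begin{equation}\label{levels}
|S_\lambda|\le C\ep n/\lambda^2.
\end{equation}
Our first weights are
\[
w'_v=\max(d(v)-1,0)=\int_1^{4k}\mathbf 1_{S_\lambda}(v)\,d\lambda.
\]
They satisfy $w'_v\le4k$ and, by \eqref{levels}, $\sum_vw'_v\le C\ep n$.

If $S'\subset\cN$ has at most $k$ elements, then \eqref{mixing} and \eqref{levels} give
\begin{equation}\label{spill}
\sum_{x\in S'}(Rw')_x\le\frac{Ck}n\int_1^{4k}(|S_\lambda|+k)\,d\lambda\le Ck\Big(\ep+\frac{k^2}n\Big)\le k.
\end{equation}
Hence fewer than $k$ elements $x\in\cN$ have $(Rw')_x>1$. Put $w''_x=(Rw')_x$ for these elements and $w''_x=0$ for the others. Then $w''-Rw'\ge-1$ on $\cN$. By \eqref{spill} we have $\sum_xw''_x\le k$, and so $Rw''\le Ck^2/n\le1$ by \eqref{pair}.

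The weights $w=w'+w''$ satisfy the two size conditions, and
\[
w-Rw=w'+(w''-Rw')-Rw''\ge(d-1)-1-1.\qedhere
\]
\end{proof}

\subsection{The correction term $\cE_3$ and the cross term $\cE_4$}

\begin{lem}\label{sizeY}
With these weights, the matrix $Y$ of \eqref{defY} satisfies
\begin{gather*}
\ell_x(Y)\ge d(x)-3,\qquad|\cE_4(x)|\le Ck^{3/2}n^{-1/2}\qquad(x\in\cN),\\
\ell_x(Y)\ge-y(x)/4\qquad(x\text{ short},\ x\notin\cN),\\
\|Y\|\le C\sqrt{k/n},\qquad|\tr Y|\le1.
\end{gather*}
\end{lem}

\begin{proof}
For every $x\in\cL$,
\[
\ell_x(Y)=\sum_{v\in\cN}s_vs_xw_v\big(\ip{\hat v}{\hat x}^2-\ip{J\hat v}{\hat x}^2\big).
\]
A term with $v=x$ equals $w_x$, and any other term is at least $-w_v\rho(v,x)$. For $x\in\cN$ this gives $\ell_x(Y)\ge w_x-(Rw)_x\ge d(x)-3$. For short $x\notin\cN$, \eqref{pair} gives $\ell_x(Y)\ge-C\ep\,y(x)\ge-y(x)/4$.

For $x\in\cN$, we use \eqref{entries} and then \eqref{pair}, separating the term $v=x$:
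\[
|\cE_4(x)|\le\sum_vw_v\,|\ip{X\hat x}{\xi_v\hat x}|\le\frac{Ck}n\sum_vw_v\,\rho(v,x)^{1/2}\le\frac{Ck}n\big(5k+C\sqrt{kn}\big).
\]
By \eqref{xi} we have $|\tr(\xi_v\xi_x)|\le2\rho(v,x)$. Therefore
\[
\|Y\|^2\le\|Y\|_F^2\le\frac8{n^2}\Big(\sum_vw_v^2+\frac{Ck}n\Big(\sum_vw_v\Big)^2\Big)\le\frac{Ck}n.
\]
Finally, $|\tr Y|\le\frac2n\sum_vw_v\le C\ep\le1$.
\end{proof}

\section{Complementary proofs: the initial lattice}\label{complement}

We obtain $L$ by lifting a random subspace modulo a prime, a classical device (see \cite{Rog} and \cite{Loe}). Duality imposes congruences on tuples of lattice vectors. Ignoring them would cost a factor $\log n$ in Proposition \ref{initial}(c), so we shall show that they hold with essentially the expected probability.

\subsection{A random lattice}

Fix a prime $p$ with $n^{10}\le p\le2n^{10}$. Put $a_1=p^{1-g/n}$ and $a_{-1}=p^{g/n}$. Both are asymptotic to $\sqrt p$, and both equal $\sqrt p$ for even $n$.

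In case (S), let $\cC_1\subset\F_p^n$ be a uniformly random Lagrangian subspace for the form $\ip{Jz}{z'}$. In case (D), let $\cC_1$ be a uniformly random subspace of dimension $g$, and let $\cC_{-1}$ be its orthogonal complement. The lattice
\[
L=a_1^{-1}\{z\in\Z^n:\ z\bmod p\in\cC_1\}
\]
has covolume $1$. It is symplectic in case (S). In case (D) its dual is given by the same formula with $a_{-1}$ and $\cC_{-1}$. We represent an element $x\in\cL$ of type $s$ by the integer vector $z=a_sx$, and by the height of $z$ we mean that of $x$. If $x$ is short, then $|z|\le\sqrt{pn}<p$, so $z$ is nonzero modulo $p$.

Fix $j\le2k$ and types $s_1,\dots,s_j$. We call a tuple $(z_1,\dots,z_j)$ of integer vectors \emph{independent} if its vectors of each type are linearly independent modulo $p$. For $z_i\bmod p$ to lie in $\cC_{s_i}$ for all $i$, it is necessary that
\begin{equation}\label{cong}
\begin{cases}
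\ip{Jz_i}{z_l}\equiv0\pmod p\quad\text{for }i<l,&\text{in case (S)},\\
\ip{z_i}{z_l}\equiv0\pmod p\quad\text{for }s_i=1,\ s_l=-1,&\text{in case (D)}.
\end{cases}
\end{equation}
Let $\nu\le j^2$ be the number of these congruences. For an independent tuple which satisfies them,
\begin{equation}\label{inclusion}
\PP\big(z_i\bmod p\in\cC_{s_i}\text{ for all }i\big)\le p^\nu\prod_{i=1}^ja_{s_i}^{-n}.
\end{equation}
In case (S), suppose that $\cC_1$ contains the span $U$ of the first $i$ vectors. Then $\cC_1/U$ is a uniform Lagrangian subspace of a symplectic space of dimension $2(g-i)$. It contains a given nonzero vector with probability $1/(p^{g-i}+1)\le p^{i-g}$, and multiplying these bounds gives \eqref{inclusion}. In case (D), let $j_+$ and $j_-$ count the vectors of types $1$ and $-1$. The span $U$ of the former lies in $\cC_1$ with probability at most $p^{-j_+(n-g)}$. Given this, $\cC_{-1}$ is a uniform subspace of $U^\perp$ of codimension $g-j_+$. It contains the latter with probability at most $p^{-j_-(g-j_+)}$, which again gives \eqref{inclusion}.

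\subsection{Comparison with Gaussian vectors}

Let $\zeta_1,\dots,\zeta_j$ be independent random vectors, where $\zeta_i$ is obtained from a centered Gaussian vector of covariance $\sigma_i^2I$, $\sigma_i=a_{s_i}r/\sqrt n$, by rounding each coordinate to the nearest integer. Since $\sigma_i\asymp\sqrt p$, the coordinates are centered and have subgaussian norm at most $C\sqrt p$.

Let $z\in\Z^n$ have type $s_i$ and height $y\in[0,n^{2/3}]$. Then $|z|^2/(2\sigma_i^2)=\frac n2e^{2y/n}\le\frac n2+2y$. Jensen's inequality on the unit cube centered at $z$, followed by \eqref{stirling}, gives
\[
\PP(\zeta_i=z)\ge(2\pi\sigma_i^2)^{-n/2}\exp\Big(-\frac{|z|^2+n/12}{2\sigma_i^2}\Big)\ge a_{s_i}^{-n}e^{-k-2y}.
\]
Let $\mathcal B\subset(\Z^n)^j$ and $H\ge0$. Consider the independent tuples in $\mathcal B$ which represent short elements of $\cL$ of the given types, with positive heights of sum at most $H$. By \eqref{inclusion}, their expected number is at most
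\begin{equation}\label{compare}
e^{jk+2H}\,p^\nu\ \PP\big(\zeta\in\mathcal B\text{ and }\zeta\text{ satisfies \eqref{cong}}\big),\qquad\zeta=(\zeta_1,\dots,\zeta_j).
\end{equation}

We write $\|u\|_p$ for the distance from an integer $u$ to $p\Z$, and $e_p(u)=e^{2\pi iu/p}$.

\begin{lem}\label{spread}
Let $\eta$ be a coordinate of some $\zeta_i$, and let $h,b\in\Z$.
\begin{enumerate}
\item[(i)] If $1\le A\le\sqrt p/2$ and $\|h\|_p\ge A$, then $\PP(\|h\eta+b\|_p<A\sqrt p/4)\le1-c$.
\item[(ii)] If $\|h\|_p\ge\sqrt p/4$, then $|\EE\,e_p(h\eta)|\le1-c$.
\item[(iii)] Let $u,v$ be vectors whose entries, taken together, are distinct coordinates of $\zeta$. If the integer matrix $Q$ is nonzero modulo $p$, then $|\EE\,e_p(u^TQv)|\le1-c$.
\end{enumerate}
\end{lem}

\begin{proof}
In (i), put $m=\lceil A\sqrt p/(2\|h\|_p)\rceil$. Then $1\le m\le\sqrt p$ and $A\sqrt p/2\le m\|h\|_p\le p/2$. Hence $\|hm\|_p\ge A\sqrt p/2$. Since $\sigma_i\asymp\sqrt p$, the measure
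\[
\mu(t)=\min\big(\PP(\eta=t),\PP(\eta=t+m)\big)\qquad(t\in\Z)
\]
has mass at least $c$. The law of $\eta$ dominates $\frac12(\mu(\cdot)+\mu(\cdot-m))$. At most one of the two values $\eta=t$ and $\eta=t+m$ satisfies the inequality in (i), and (i) follows.

For (ii) we use the same construction with $A=\sqrt p/4$. Then $\|hm\|_p\ge p/8$, so that $|e_p(ht)+e_p(h(t+m))|\le2\cos(\pi/8)$ for all $t$. The same domination gives (ii).

For (iii), choose an entry $Q_{il}$ which is nonzero modulo $p$. By (i) with $A=1$, applied to $u_i$, the coefficient $h$ of $v_l$ in $u^TQv$ satisfies $\|h\|_p\ge\sqrt p/4$ with probability at least $c$. Condition on $u$ and apply (ii) to $v_l$.
\end{proof}

Write $\zeta_i=\zeta'_i+\zeta''_i$, where $\zeta''_i$ is the part supported on the coordinates $l$ and $g+l$ with $1\le l\le\lceil n^{1/4}\rceil$. Condition on $\zeta'$. Any nontrivial linear combination modulo $p$ of the forms in \eqref{cong} is then a constant plus a sum of at least $n^{1/4}$ independent bilinear forms as in Lemma \ref{spread}(iii). There is one such form for each pair of coordinates $\{l,g+l\}$ in case (S), and one for each coordinate in case (D). By orthogonality of characters, and since $p^\nu\le e^{Ck^3}$,
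\begin{equation}\label{equid}
\PP\big(\zeta\text{ satisfies \eqref{cong}}\ \big|\ \zeta'\big)\le p^{-\nu}+(1-c)^{n^{1/4}}\le2p^{-\nu}.
\end{equation}

\subsection{Proof of Proposition \ref{initial}}

\subsubsection*{Properties \textup{(a)} and \textup{(b)}}
The number of integer points in a ball of radius $R$ is at most the volume of the ball of radius $R+\sqrt n/2$. Recall that $\cL$ has at most two types and contains one vector from each pair $\pm x$. By \eqref{inclusion} with $j=1$, we have for $0\le u\le n^{2/3}$
\[
\EE\,\#\{x\in\cL:\ y(x)\le u\}\le\frac{e^u}{10}\Big(1+\frac C{\sqrt p}\Big)^n\le\frac{e^u}9.
\]
In particular (a) fails with probability at most $\frac19$. For any nonincreasing function $f\ge0$ on $[0,\infty)$, integrating over the level sets of $f$ gives
\[
\EE\sum_{0<y(x)\le n^{2/3}}f(y(x))\le f(0)+\int_0^\infty f(y)e^y\,dy.
\]
For $f(y)=e^{-2y}$ the right side is $2$. For $f=\phi$ it is at most $6e^{\tau/2}$, because $\phi(0)\le2$ and
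\[
\int_0^\infty\PP(|G_t|\ge y)e^y\,dy\le\EE\,e^{|G_t|}\le2e^t.
\]
By Markov's inequality, (a) and (b) hold together with probability at least $\frac12$. In the two remaining steps we only consider vectors of positive height.

\subsubsection*{Property \textup{(c)} for independent tuples}
For a tuple $z$, let $\Gamma(z)$ be the Hermitian $j\times j$ matrix with zero diagonal and off-diagonal entries $\ip{z_i}{z_l}+\sqrt{-1}\,\ip{Jz_i}{z_l}$. Let $K$ be a large absolute constant, and let $H$ be an integer with $jk\le H\le3kn^{2/3}$. Vectors of positive height have $|z_i|^2\ge cpn$. So if $\sum_{i\ne l}\rho(z_i,z_l)>KH/n$, then $z$ belongs to
\[
\mathcal B=\big\{z:\ \|\Gamma(z)\|_F\ge c_0\,p\sqrt{KHn}\big\}
\]
for an absolute constant $c_0>0$.

We have $\Gamma(\zeta)=\Gamma(\zeta')+\Gamma(\zeta'')$ and $\|\Gamma(\zeta'')\|_F\le\sum_i|\zeta''_i|^2$. The last sum involves $O(kn^{1/4})$ coordinates, so Lemma \ref{HW} gives
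\[
\PP\big(\|\Gamma(\zeta'')\|_F>p\sqrt{Hn}\big)\le2e^{-c\sqrt{Hn}}.
\]
If $W$ is Hermitian with $\|W\|_F=1$, then $\tr(W\Gamma(\zeta'))$ is a real quadratic form of mean zero in the coordinates of $\zeta'$. Its matrix has operator norm at most $2$ and Frobenius norm at most $2\sqrt n$. We apply Lemma \ref{HW} to each $W$ in a $\frac12$-net of size at most $5^{j^2}$. As $KH\le n$, this gives
\[
\PP\big(\|\Gamma(\zeta')\|_F\ge\tfrac12c_0\,p\sqrt{KHn}\big)\le2\cdot5^{j^2}e^{-cKH}.
\]
For $K\ge4/c_0^2$, the event $\zeta\in\mathcal B$ implies one of the last two events. The second depends only on $\zeta'$, so \eqref{equid} applies to it. The quantity \eqref{compare} is therefore at most
\[
e^{3H}\Big(2p^\nu e^{-c\sqrt{Hn}}+4\cdot5^{j^2}e^{-cKH}\Big)\le e^{-H}
\]
when $K$, and then $n$, are large. Here we used $j^2\le2H$ and $H+k^3=o(\sqrt{Hn})$.

The sum of $e^{-H}$ over $H\ge jk$, over the at most $2^j$ choices of types, and over $j$ is $o(1)$. Given a tuple, we take $H=\lceil jk+\sum_iy(x_i)\rceil$. We conclude that, with probability $1-o(1)$, property (c) holds for all independent tuples, with $C=2K$.

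\subsubsection*{Excluding dependent tuples}
Let $j\le2k$, and let all the types be equal. Let $\mathcal B$ now be the set of tuples for which there are integers $b_1,\dots,b_j$ with $\max_i\|b_i\|_p>p^{1/4}$ such that every coordinate $u$ of $\sum_ib_iz_i$ has $\|u\|_p<p^{3/4}/4$. By Lemma \ref{spread}(i) with $A=p^{1/4}$, we have $\PP(\zeta\in\mathcal B)\le p^j(1-c)^n$. We apply \eqref{compare} with $H=2kn^{2/3}$ and sum over $j$ and the type. With probability $1-o(1)$, no independent tuple of short elements of $\cL$ lies in such a set $\mathcal B$.

Fix a lattice with this property which also satisfies (a), (b), and (c) for independent tuples. Suppose that some set of at most $2k$ distinct short elements of one type $s$ is linearly dependent modulo $p$. Choose a maximal independent subset $z_1,\dots,z_j$ and another element $z$ of the set. Then
\[
z\equiv\sum_ib_iz_i\pmod p\qquad\text{with }|b_i|<p/2.
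\]
Since $|z|\le\sqrt{pn}<p^{3/4}/4$ and $(z_1,\dots,z_j)\notin\mathcal B$, all the $|b_i|$ are at most $p^{1/4}$. The two sides differ by a vector of norm at most $(1+2kp^{1/4})\sqrt{pn}<p$, so they are equal.

Property (c) for independent pairs gives $|\ip{\hat z_i}{\hat z_l}|\le Cn^{-1/6}$ for $i\ne l$. Hence
\[
(1+o(1))\,a_s^2r^2\ge|z|^2\ge(1-Ckn^{-1/6})\sum_ib_i^2|z_i|^2\ge(1-o(1))\,a_s^2r^2\sum_ib_i^2.
\]
This forces $z=\pm z_i$ for some $i$, contrary to the definition of $\cL$.Every tuple of at most $2k$ distinct short elements is thus independent. So (c) holds in general, and Proposition \ref{initial} is proved. \qed

\end{document}
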